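\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\setlist{nosep,topsep=0.5ex}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{note}{Note}
\newcommand{\pc}[1]{G\langle #1\rangle}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}

\title{Steiner mincuts of a fully dynamic graph\\ in subpolynomial update time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G=(V,E)$ be an undirected unweighted multigraph on $n$ vertices, let $S\subseteq V$ be a set of terminals, and let $\lambda$ be the least number of edges whose removal disconnects $S$. The connectivity carcass of Dinitz and Vainshtein represents all cuts attaining $\lambda$, called $S$-mincuts. Their algorithm for updating it handles only edge insertions that leave $\lambda$ unchanged. Fully dynamic algorithms with subpolynomial update time are known for the extreme cases $|S|=2$ and $S=V$, each for a restricted range of $\lambda$. We obtain the following results for an arbitrary, changing set $S$ and any threshold $k$.
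\begin{enumerate}
\item There is a deterministic algorithm that handles insertions and deletions of edges and of terminals in $k^{O(1)}n^{o(1)}$ amortized time, and maintains $\lambda$ and an $S$-mincut whenever $\lambda\le k$. Under the OMv conjecture, a polynomial dependence on $k$ is necessary.
\item The algorithm gives access to \emph{all} $S$-mincuts. Given vertex sets $A$ and $B$, it finds an $S$-mincut separating $A$ from $B$, or reports that there is none, in $(|A|+|B|)\,k^{O(1)}n^{o(1)}$ time.
\item Both results rest on a structural property of $S$-mincuts. If $\lambda^2+1$ units of flow are sent from a vertex to $S$ as evenly as possible, then every $S$-mincut has a terminal receiving flow on the side of that vertex.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=(V,E)$ be an undirected unweighted multigraph with $n$ vertices and $m$ edges, and let $S\subseteq V$ be a set of \emph{terminals}. A cut with terminals on both sides is an \emph{$S$-cut}. An $S$-cut with the fewest edges is a Steiner mincut, or \emph{$S$-mincut}, and we write $\lambda$ for its number of edges. Taking $S=\{s,t\}$ gives the $(s,t)$-mincuts, and taking $S=V$ gives the global mincuts.

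For a fixed graph, the structure of these cuts is well understood. The $(s,t)$-mincuts are described by a DAG \cite{PQ80} and the global mincuts by a cactus \cite{DKL76}. Dinitz and Vainshtein \cite{DV94,DV00} unified the two in the \emph{connectivity carcass}, for which Baswana and Pandey \cite{BP25} gave the first complete proofs. The carcass consists of a quotient graph called the flesh, a cactus called the skeleton, and a projection of the flesh onto paths of the skeleton. A structure of this kind allows one to answer the following query, with which \cite{BP25} motivates the subject.

\begin{quote}
\textbf{Separation query.} Given disjoint non-empty sets $A,B\subseteq V$, is there an $S$-mincut with $A$ on one side and $B$ on the other?
\end{quote}

\noindent
For instance, two vertices belong to the same unit of the flesh exactly when the answer for them is negative. The failure of an edge lowers $\lambda$ exactly when the answer for its endpoints is positive.

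The carcass was conceived as a tool for graphs that change. Yet the update algorithm of Dinitz and Vainshtein \cite{DV94,DV95} allows only edge insertions, and only as long as $\lambda$ does not grow. Baswana and Pandey conclude \cite{BP25} with the hope that the theory can be brought to bear on dynamic mincuts. In this article we show how to maintain $\lambda$, and to answer separation queries, when both the edges and the terminals change arbitrarily.

\subsection{Overview of earlier work}

\paragraph{Two terminals.}
Jin and Sun \cite{JS21} gave a deterministic fully dynamic algorithm that tests whether two given vertices are $k$-edge-connected. Its worst-case update and query time is $n^{o(1)}$ for $k=(\log n)^{o(1)}$. It builds on the connectivity-$k$ mimicking networks of Chalermsook et al.\ \cite{CDK21}. Liu \cite{Liu21} constructed such networks in time polynomial in $n$ and $k$, and raised the goal of a dynamic algorithm whose dependence on $k$ is polynomial. For $k\le2$, polylogarithmic worst-case time is known \cite{MPY26}.

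\paragraph{All vertices as terminals.}
Thorup \cite{Tho07} maintained a global mincut of polylogarithmic size in $\tilde O(\sqrt n)$ time per update. Jin, Sun, and Thorup \cite{JST24} reached $n^{o(1)}$ time for $\lambda=(\log n)^{o(1)}$. El-Hayek, Henzinger, and Li \cite{EHL26} extended the range to $\lambda\le2^{\Theta(\log^{3/4-\zeta}n)}$ for any constant $\zeta>0$. For simple graphs and unrestricted $\lambda$, Kenneth-Mordoch and Krauthgamer \cite{KK26} obtained $\tilde O(n^{12/13})$ time.

\paragraph{An arbitrary set of terminals.}
The skeleton can be computed from scratch with polylogarithmically many max-flows \cite{HHS24}. A \emph{single} edge update is handled by sensitivity oracles, which now exist in linear space for all pairs of vertices \cite{BP22,BKP26,BPP26}. For a sequence of updates, one can ask $|S|-1$ pair queries after each update, but that takes $\Omega(|S|)$ time. Leaving aside very small values of $\lambda$, we know of no earlier fully dynamic algorithm for general $S$ whose update time is sublinear in $n$.

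\subsection{Our Contribution}

An \emph{update} inserts an edge, deletes an edge, adds a vertex to $S$, or removes a vertex from $S$. We put $\lambda=\infty$ if $|S|\le1$. Cuts are reported by listing their edges.

\medskip\noindent
1. \textbf{Fully dynamic Steiner mincuts.} The following theorem is our main result.

\begin{theorem}\label{thm:main}
For every integer $k\ge1$, there is a deterministic data structure with $(m+n)\,k^{O(1)}n^{o(1)}$ preprocessing time and $k^{O(1)}n^{o(1)}$ amortized update time that has the following properties.
\begin{enumerate}
\item After each update, it reports $\lambda$ and an $S$-mincut if $\lambda\le k$, and reports that $\lambda>k$ otherwise.
\item Suppose $\lambda\le k$. Let $A,B\subseteq V$ be disjoint, and suppose each of them has a vertex that is connected to a terminal. In $(|A|+|B|)\,k^{O(1)}n^{o(1)}$ worst-case time, the structure reports an $S$-mincut separating $A$ from $B$, or that there is none.
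\end{enumerate}
\end{theorem}

The condition on $A$ and $B$ holds for all non-empty sets when $G$ is connected, as is assumed in \cite{BP25}. The update time is subpolynomial for every $k=n^{o(1)}$. So the theorem covers all terminal sets, in a range of $\lambda$ wider than the ranges quoted above for either extreme. Unlike the bounds of \cite{JS21,JST24}, our update time is amortized. The exponent of $k$ is a large constant that we have not tried to optimize.

A standard reduction from online matrix-vector multiplication (OMv) \cite{HKNS15} shows that this range is the best possible.

\begin{theorem}\label{thm:lower}
Assume the OMv conjecture. Fix $0<\delta\le1$ and $\epsilon>0$, and let $k=\lceil n^\delta\rceil$. No algorithm with polynomial preprocessing time maintains $\min(\lambda,k+1)$ in $O(k^{1/2-\epsilon})$ amortized update time, even for a fixed set of two terminals.
\end{theorem}

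\begin{note}
The access to the $S$-mincuts has to be implicit. Let $G$ be a path $s,v_1,\dots,v_r,t$ and $S=\{s,t\}$. Inserting the edge $(v_1,v_r)$ merges $r$ units of the flesh, and deleting it splits them again. So the carcass itself cannot be stored explicitly within our time bound.
\end{note}

\noindent
2. \textbf{Locating terminals without the skeleton.} In the carcass, the projection of a vertex $x$ tells us which terminals accompany $x$ in an $S$-mincut. We show that one flow computation finds such terminals. Call $U\subseteq V$ \emph{lean} if no set containing the same terminals as $U$ defines a cut with fewer edges. Both sides of an $S$-mincut are lean. An integral flow is \emph{balanced} if it spreads over the edges as evenly as possible, in the sense of Definition~\ref{def:balanced}.

\begin{theorem}\label{thm:structure}
Let $x\notin S$ be a vertex connected to a terminal, let $k\ge1$, and let $f$ be a balanced flow of value $k^2+1$ from $x$ to $S$. Every lean set that contains $x$ and has at most $k$ edges leaving it contains a terminal that receives flow in $f$.
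\end{theorem}

Leanness is essential here. Consider a complete binary tree of depth $k$ with root $x$, whose leaves are the terminals. Each of the $2^k$ root-to-leaf paths has $k$ edges leaving it, and no two of them share a terminal. Evenly spread flows are classical (see Megiddo \cite{Meg74}), but to our knowledge this property of them is new.

\subsection{Overview of the approach}

The algorithm has three layers.

The first layer deals with a small set $K$ of vertices. We keep the dynamic expander hierarchy of Goranci, R\"acke, Saranurak, and Tan \cite{GRST21}, which describes all cuts approximately. For each of its clusters with a small boundary, we keep an exact summary of small size. Summaries are computed bottom-up, as in the recursive understanding technique \cite{KT11}. A local flow computation discards most of a cluster, and the cut-covering lemma of Kratsch and Wahlstr\"om \cite{KW20} shrinks what remains. The summaries yield, on demand, a small quotient graph that preserves the small mincuts among the vertices of $K$. Taking $K=S$ would cost $\Omega(|S|)$ time, so this layer is not sufficient.

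The second layer is the heart of the algorithm. Given a vertex $x$, it finds a few terminals, called \emph{witnesses}, such that every $S$-mincut has a witness on the side of $x$. It explores an implicit quotient of $G$ starting from $x$, and uses balanced flows to decide where to go next. With witnesses for one vertex of $A$ and one vertex of $B$, a separation query becomes a question about a small set $K$.

The third layer maintains $\lambda$. For each $j\le k+1$ it adds dummy edges that keep $S$ $j$-edge-connected, and uses separation queries to remove them as soon as possible.

\subsection{Organization of the manuscript}
Section~\ref{sec:prelim} fixes the notation and states the two known results on which we build. Section~\ref{sec:flow} proves Theorem~\ref{thm:structure} and derives a local search procedure from it. Section~\ref{sec:summary} constructs and maintains the summaries. Section~\ref{sec:witness} shows how to find witnesses. Section~\ref{sec:dynamic} proves Theorems~\ref{thm:main} and~\ref{thm:lower}. Appendix~\ref{app:cover} contains a proof of the deterministic cut-covering lemma in the form that we need.

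\section{Preliminaries}\label{sec:prelim}

For disjoint vertex sets $A$ and $B$ of a graph, $c(A,B)$ is the number of edges between them. We write $\overline A$ for the complement of $A$, and call $c(A)=c(A,\overline A)$ the \emph{capacity} of the cut defined by $A$. For $W\subseteq U$ we have
\begin{equation}\label{eq:remove}
c(U\setminus W)-c(U)=c(W,U\setminus W)-c(W,\overline U).
\end{equation}

\begin{definition}[Stable set]
Suppose some vertices of a graph are designated as \emph{sinks}. A set $U$ is \emph{stable} if $c(U\setminus W)\ge c(U)$ for every $W\subseteq U$ that contains no sink.
\end{definition}
A lean set is stable when the terminals are the sinks.

\subsection{Pieces and their colourings}

We shall modify a cut inside several regions of the graph independently. For this it is convenient to assign edges, as well as vertices, to the sides of a cut.

\begin{definition}[Piece and quotient]
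A \emph{piece} is a multigraph in which some edges, called \emph{ports}, have only one end. The other edges are \emph{inner}. For $X\subseteq V$, the piece $\pc X$ consists of the subgraph induced by $X$ and one port for each edge leaving $X$. A \emph{quotient} of a piece or of a graph is obtained by merging vertices and discarding the inner edges whose two ends have been merged. We allow a quotient to have additional isolated vertices.
\end{definition}

Every edge of a quotient is an edge of the original. A vertex set of a quotient of $G$ therefore \emph{lifts} to a vertex set of $G$ with the same edges leaving it. In a piece, $c(\cdot)$ counts inner edges only, while the degree of a vertex counts ports as well.

\begin{definition}[Colouring]
A \emph{colouring} of a piece gives each vertex and each edge the colour $0$ or $1$. Its \emph{cost} is the number of pairs $(v,e)$ such that $v$ is an end of $e$ and their colours differ. A colouring $\chi'$ of a quotient \emph{matches} a colouring $\chi$ of the original piece if they agree on all ports and $\chi'$ costs no more than $\chi$.
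\end{definition}

Cost is a sum over vertices, so it is additive over the pieces defined by a partition of the vertex set. A set $U\subseteq V$ gives a colouring of $G$ of cost $c(U)$: give colour $1$ to exactly the vertices of $U$, and colour each edge like one of its ends. Conversely, if $U$ is the set of vertices of colour $1$ in any colouring, then the cost is at least $c(U)$.

Fix a colouring $\alpha$ of the ports of a piece. Let $\cost_\alpha(U)$ be the least cost of a colouring that extends $\alpha$ and in which $U$ is the set of vertices of colour $1$. It equals $c(U)$ plus the number of ports coloured differently from their end. Let $p(W)$ be the number of ports with their end in $W$.

\begin{definition}[Tight set]
A vertex set $U$ of a piece is \emph{tight} if every non-empty $W\subseteq U$ satisfies
\[ p(W)+c(W,U\setminus W)-c(W,\overline U)\ge1 .\]
\end{definition}

\begin{lemma}\label{lem:tight}
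If $\cost_\alpha(U')>\cost_\alpha(U)$ for every $U'\subsetneq U$, then $U$ is tight.
\end{lemma}
\begin{proof}
Removing $W$ from $U$ raises the contribution of the ports by at most $p(W)$, and raises the total by at least $1$. Now apply \eqref{eq:remove}.
\end{proof}

The next lemma is a form of the cut-covering lemma. Kratsch and Wahlstr\"om \cite{KW20} proved it with a randomized algorithm, and Koana and Kumabe \cite{KoK26} recently derandomized their method. Appendix~\ref{app:cover} gives a complete proof.

\begin{lemma}[Cut covering]\label{lem:cover}
Given a piece with at most $p$ ports, $p\ge1$, one can compute in deterministic polynomial time a quotient with at most $35p^3$ vertices and at most $35p^3$ edges in which every colouring of the piece is matched.
\end{lemma}

\subsection{The expander hierarchy}\label{sec:hierarchy}

The following theorem is the deterministic version of Theorem~1.1 of \cite{GRST21}, together with Corollary~1.2 there. Property ${\cal P}_2$ is the part of being a tree sparsifier of quality $q$ that we need.

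\begin{theorem}[Goranci, R\"acke, Saranurak, and Tan]\label{thm:grst}
There are $q,h=n^{o(1)}$ and a deterministic algorithm that, for an unweighted $n$-vertex graph undergoing edge insertions and deletions, explicitly maintains a rooted forest with the following properties in $n^{o(1)}$ amortized time per update.
\begin{enumerate}
\item[${\cal P}_1$:] The leaves are the vertices of the graph, and the depth is at most $h$. We use the same letter $X$ for a node and for the set of leaves below it. Each node $X$ stores its \emph{weight} $c(X)$, and roots have weight $0$.
\item[${\cal P}_2$:] For every $U\subseteq V$ there is a $0/1$ colouring $\tau$ of the nodes such that $U$ is the set of leaves of colour $1$, and the nodes coloured differently from their parents have total weight at most $q\cdot c(U)$.
\end{enumerate}
\end{theorem}

Since the forest is explicit, the amortized number of changes to its nodes, parent pointers, and weights is $n^{o(1)}$. We detach every node of weight $0$ from its parent, and ignore nodes left without leaves. This preserves all of the above, and now every non-root has weight at least $1$. By ${\cal P}_1$ and ${\cal P}_2$, the leaf sets of the trees are then exactly the connected components of the graph.

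\begin{remark}\label{rem:simple}
We apply Theorem~\ref{thm:grst} only to simple graphs. Of any bundle of parallel edges we use at most $k+1$, which does not affect the cuts of capacity at most $k$. We subdivide each edge used by a vertex from a pool of isolated vertices, and rebuild with a pool twice as large when the pool runs out. Mincuts between sets of original vertices correspond in the obvious way. The new graph has between $n$ and $O(kn^2)$ vertices, so a factor subpolynomial in its size is $k^{O(1)}n^{o(1)}$. Thus we may treat $G$ as a simple graph on a fixed vertex set in Sections~\ref{sec:summary}, \ref{sec:witness}, and~\ref{sec:query}.
\end{remark}

Throughout, we put
\[ \beta=\lceil qk\rceil \qquad\text{and}\qquad \gamma=35\beta^3 .\]
We call a quantity \emph{small} if it is bounded by a fixed polynomial in $\beta$, $h$, and $\log n$. A small quantity is $k^{O(1)}n^{o(1)}$.

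\section{Balanced flows and stable sets}\label{sec:flow}

In this section $J$ is an arbitrary multigraph with designated sinks. Let $P$ be a set of non-sinks, and let $x\in P$ be a vertex connected to $\overline P$. We regard $\overline P$ as a single vertex $z$, while remembering the actual ends of the edges. Let $M$ be one more than the number of edges with an end in $P$.

\begin{definition}[Balanced flow]\label{def:balanced}
Consider the integral flows of value $N$ from $x$ to $z$, with no capacity constraints. Such a flow $f$ is \emph{balanced} if it minimizes $\sum_e M^{|f(e)|}$.
\end{definition}

Cancelling a cycle lowers the objective, so a balanced flow is acyclic. In particular, no flow enters $P$ from $z$. To compute a balanced flow, replace each edge by $N$ unit arcs in each direction, with costs $M^i-M^{i-1}$ for $1\le i\le N$, and find a minimum cost flow. This takes time polynomial in $M$ and $N$.

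When we speak of the flow on an edge in a given direction, the amount is negative if the flow goes the other way. We first show that every heavily loaded edge starts behind a cut that is heavily loaded throughout.

\begin{lemma}\label{lem:level}
Let $f$ be a balanced flow. For each integer $\theta\ge1$ there is a set $W_\theta\subseteq P$ with the following properties.
\begin{enumerate}
\item Every edge leaving $W_\theta$ carries at least $\theta$ units out of $W_\theta$.
\item If an edge carries more than $\theta$ units from $u$ to $v$, then $u\in W_\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a path \emph{cheap} if each of its edges carries fewer than $\theta$ units in the direction of travel. Let $W_\theta$ consist of the vertices of $P$ with no cheap path to $z$. Assertion (1) is immediate.

For assertion (2), suppose that an edge $e$ carries more than $\theta$ units from $u$ to $v$ and that $u\notin W_\theta$. Since no flow leaves $z$, we have $u\in P$, and so there is a cheap path from $u$ to $z$. By conservation and acyclicity, there is also a path from $u$ to $z$ that begins with $e$ and carries positive flow on every edge. Follow the cheap path until it first meets the other path at a vertex $w\ne u$. The two subpaths from $u$ to $w$ share no edge. Move one unit of flow from the second subpath to the cheap one.

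The cheap subpath has fewer than $M$ edges, and the term of each rises by at most $M^\theta-M^{\theta-1}$. The term of $e$ falls by at least $M(M^\theta-M^{\theta-1})$, and the other terms on the second subpath fall too. So the objective decreases, a contradiction.
\end{proof}

We now show that a balanced flow cannot escape entirely from a stable set of small capacity.

\begin{lemma}\label{lem:escape}
Let $f$ be a balanced flow of value $N=k^2+1$. Let $U$ be a stable set with $x\in U$ and $c(U)\le k$. Then some edge from $U\cap P$ to $U\setminus P$ carries positive flow.
\end{lemma}
\begin{proof}
Let $\mu\ge0$ be the total flow on the edges from $U\cap P$ to $U\setminus P$. Call an edge an \emph{exit} if it carries positive flow from $U\cap P$ to $\overline U$. Number the exits $1,\dots,a$ so that their flows satisfy $\theta_1\le\dots\le\theta_a$. Note that $a\le k$. Put $\sigma_i=\mu+\theta_1+\dots+\theta_i$ for $0\le i\le a$. Conservation of flow on $U\cap P$ gives $\sigma_a\ge N$.

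We claim that, for each $1\le i\le a$,
\begin{equation}\label{eq:exit}
(a-i+1)(\theta_i-1)\le\sigma_{i-1}.
\end{equation}
This is trivial if $\theta_i=1$. Otherwise let $\theta=\theta_i-1$ and $W=W_\theta\cap U$. By Lemma~\ref{lem:level}(2), the exits $i,\dots,a$ start in $W$, so $c(W,\overline U)\ge a-i+1$. The set $W$ contains no sink and $U$ is stable. Hence \eqref{eq:remove} gives $c(W,U\setminus W)\ge a-i+1$. Each edge from $W$ to $U\setminus W$ leaves $W_\theta$, and so carries at least $\theta$ units by Lemma~\ref{lem:level}(1). Thus at least $(a-i+1)\theta$ units flow from $W$ to $U\setminus W$.

Some of these units enter $U\setminus P$ directly, and the rest enter $(U\cap P)\setminus W$. The latter set absorbs no flow and sends none to $W$. Flow can leave it only towards $U\setminus P$ or through the exits $1,\dots,i-1$. So the flow from $W$ to $U\setminus W$ is at most $\sigma_{i-1}$. This proves \eqref{eq:exit}.

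Since $\sigma_i=\sigma_{i-1}+\theta_i$, inequality \eqref{eq:exit} can be written as
\[ (a-i+1)\,\sigma_i\le(a-i+2)\,\sigma_{i-1}+(a-i+1). \]
Summing over $i$, the terms telescope to $\sigma_a\le(a+1)\mu+a(a+1)/2$. As $\sigma_a\ge k^2+1>a(a+1)/2$, we conclude that $\mu>0$.
\end{proof}

Theorem~\ref{thm:structure} is the case of Lemma~\ref{lem:escape} in which $J=G$, the sinks are the terminals, and $P=V\setminus S$. The freedom to choose a much smaller set $P$ gives a local algorithm.

\begin{lemma}[Local search]\label{lem:search}
Suppose every non-sink of $J$ has degree at most $\Delta$. Let $x$ be a vertex connected to a sink, and let $L\ge1$ be an integer. One can compute a set $R$ of at most $1+L(k^2+1)$ vertices such that every stable set $U$ with $x\in U$ and $c(U)\le k$ contains either a sink of $R$ or more than $L$ vertices of $R$. The algorithm takes time polynomial in $k$, $L$, and $\Delta$, and reads only the adjacency lists of the non-sinks of $R$.
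\end{lemma}
\begin{proof}
Start with $R=\{x\}$. If $x$ is a sink, stop. Otherwise repeat the following step $L$ times. Let $P$ be the set of non-sinks in $R$, compute a balanced flow of value $k^2+1$ from $x$ to $\overline P$, and add to $R$ every vertex of $\overline P$ that receives flow.

Each step adds at most $k^2+1$ vertices. By Lemma~\ref{lem:escape}, in each step some vertex of $U\setminus P$ receives flow. It is either a sink or a vertex that was not yet in $R$.
\end{proof}

\section{Summaries of the nodes of the hierarchy}\label{sec:summary}

A node $X$ of the forest is \emph{light} if $c(X)\le\beta$, and \emph{heavy} otherwise. Roots are light. The \emph{parts} of a light non-leaf node $X$ are its highest proper descendants that are light or are leaves. So each part is a light node or a heavy leaf, and the parts partition $X$. There may be very many of them.

\begin{definition}[Admissible colouring]
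A colouring $\chi$ of $\pc X$ is \emph{admissible} if its colours on the leaves extend to a colouring $\tau$ of the subtree of $X$ in which the proper descendants of $X$ coloured differently from their parents have total weight at most $\beta$. We call $\tau$ an \emph{extension} of $\chi$. A part of $X$ is \emph{deviant} if its subtree has a node whose colour is not $\tau(X)$.
\end{definition}

By ${\cal P}_2$, the colouring given by a cut of capacity at most $k$ is admissible at every node. The restriction of an admissible colouring to a descendant is again admissible.

\begin{lemma}\label{lem:deviant}
Let $X$ be a light non-leaf node, and let $\tau$ be an extension of an admissible colouring of $\pc X$. At most $\beta$ parts of $X$ are deviant, and none of them is a heavy leaf.
\end{lemma}
\begin{proof}
A heavy node must have the colour of its parent. So every heavy-leaf part, and the parent of every part, has colour $\tau(X)$. The subtree of a deviant part therefore contains a node coloured differently from its parent, and this node has weight at least $1$.
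\end{proof}

\begin{definition}[Summary]
A \emph{summary} $\cN(X)$ of a light node $X$ is a quotient of $\pc X$, with at most $\gamma$ vertices and at most $\gamma$ edges, in which every admissible colouring of $\pc X$ is matched.
\end{definition}

For a light leaf we take $\cN(X)=\pc X$. We shall compute the summary of any other light node from those of its parts, while looking at only a small number of the parts.

\subsection{Trimming a piece}

The algorithm of the next lemma is push-relabel \cite{GT88} with bounded labels, as used for local partitioning and for trimming expanders \cite{HRW20,SW19}. We need an exact guarantee for all colourings with few vertices of one colour.

\begin{lemma}[Trimming]\label{lem:trim}
Consider a piece with $p$ ports and a distinguished vertex, the \emph{centre}, in which every other vertex has degree at most $\Delta$. Let $L\ge1$ be an integer. One can compute a set $Z$ of at most $pL$ vertices, not containing the centre, with the following property. Let $\chi$ be a colouring in which the set $U_0$ of vertices of colour $1$ has size at most $L$ and avoids the centre. Then $\chi$ is matched by a colouring of the piece whose vertices of colour $1$ all lie in $U_0\cap Z$.

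The algorithm performs $O(pL^3\Delta^2)$ operations, and reads only the list of ports and the adjacency lists of the vertices of $Z$.
\end{lemma}
\begin{proof}
For each port, place $L$ tokens on its end. Each inner edge may carry a net amount of at most $L$ tokens in either direction. Every vertex $v$ has a label $\ell(v)$, initially $0$. A vertex is \emph{active} if it is not the centre, holds at least two tokens, and has label less than $L$. While there is an active vertex $v$, do the following. If some edge that can carry one more token leads from $v$ to a vertex of label $\ell(v)-1$, move one token along it. Otherwise increase $\ell(v)$ by $1$. These operations preserve the invariant
\begin{center}
if $\ell(u)\ge\ell(v)+2$, then every edge between $u$ and $v$ carries $L$ tokens from $u$ to $v$.
\end{center}
Let $Z$ be the set of vertices other than the centre that hold a token at the end. There are $pL$ tokens, so $|Z|\le pL$. A vertex never gives up its last token, so only vertices of $Z$ are ever active.

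There are at most $pL^2$ increases of labels. A vertex other than the centre holds at most $L\Delta$ tokens. So each increase adds at most $L\Delta$ to the sum, over all tokens, of the label of their position. Each move subtracts $1$ from this sum. Every step scans at most $\Delta$ edges, and the bound on the operations follows.

We now verify the property of $Z$. Let $\alpha$ be the colouring of the ports in $\chi$. Among the subsets of $U_0$ that minimize $\cost_\alpha$, let $U$ be an inclusion-minimal one. It suffices to show that $U\subseteq Z$. By Lemma~\ref{lem:tight}, $U$ is tight.

Suppose some $u_0\in U$ holds no token. Then $\ell(u_0)=0$. Since $|U|\le L$, some $j\in\{1,\dots,L\}$ is not the label of any vertex of $U$. Let $W=\{u\in U:\ell(u)<j\}$. Every vertex of $W$ is inactive and has label less than $L$, so it holds at most one token. As $u_0\in W$, the set $W$ holds fewer than $L$ tokens. On the other hand, by the invariant, every edge from $U\setminus W$ to $W$ carries $L$ tokens into $W$. So the number of tokens in $W$ is at least
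\[ L\bigl(p(W)+c(W,U\setminus W)-c(W,\overline U)\bigr)\ge L, \]
a contradiction.
\end{proof}

The same set $Z$ works with the roles of the two colours exchanged.

\subsection{Bags and reduced bags}

Let $X$ be a light non-leaf node, and let $\cY$ be a set of light parts of $X$, called \emph{holes}. Let $X_\cY$ be the set of vertices of $X$ outside the holes. Assume that summaries of the light parts are available.

\begin{definition}[Bag and reduced bag]
The \emph{bag} $\cB(X,\cY)$ is the quotient of $\pc{X_\cY}$ obtained by replacing each light part outside $\cY$ with its summary, and merging all heavy-leaf parts into one vertex, the \emph{centre}. (If there are no such parts, the centre is isolated.) The \emph{reduced bag} $\cR(X,\cY)$ is obtained by applying Lemma~\ref{lem:trim} to the bag with $L=\beta\gamma$ and $\Delta=\gamma$, and merging all vertices outside $Z$ into the centre.
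\end{definition}

\begin{lemma}\label{lem:bag}
Let $\chi$ be an admissible colouring of $\pc X$, with extension $\tau$ and $d$ deviant parts. In each of $\cB(X,\cY)$ and $\cR(X,\cY)$, the restriction of $\chi$ to $\pc{X_\cY}$ is matched by a colouring in which the centre has colour $\tau(X)$ and at most $d\gamma$ vertices have the other colour.
\end{lemma}
\begin{proof}
We first colour the bag. Every edge that leaves a part keeps its colour. The centre gets colour $\tau(X)$, which is the colour of all heavy-leaf parts by Lemma~\ref{lem:deviant}. In the summary of a part that is not deviant, give colour $\tau(X)$ to all vertices and inner edges. The cost there is the number of its ports of the other colour, and $\chi$ pays for these as well. In the summary of a deviant part, use a colouring that matches $\chi$. Since cost is additive, we have matched $\chi$ in the bag. Only vertices in the summaries of deviant parts can have the other colour.

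As $d\le\beta$, Lemma~\ref{lem:trim} applies to this colouring. It gives a matching colouring in which the set of vertices of the other colour has not grown and lies in $Z$. This descends to the reduced bag.
\end{proof}

A bag is never built explicitly. A vertex of it, other than the centre, is named by a part $Y$ and a vertex of $\cN(Y)$. Consider a port $e$ of $\cN(Y)$, and let $u$ be the end of $e$ in $G$ that is outside $Y$. Walking up the forest from $u$ tells us whether $u\in X$, which part contains $u$, and whether that part is a hole. So we can read the adjacency list of any vertex other than the centre in small time.

Each port of the bag leaves $X$ or leaves a hole. Hence there are at most $\beta(1+|\cY|)$ ports, and they can be picked out from the edges leaving these nodes. Each edge of the reduced bag is a port or has an end in $Z$. Lemma~\ref{lem:trim} therefore gives the following.

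\begin{lemma}\label{lem:reduced}
Given $\cY$ and the edges leaving $X$ and the holes, $\cR(X,\cY)$ can be built in time $1+|\cY|$ times a small factor. Its size obeys the same bound.
\end{lemma}

We define $\cN(X)$ to be the result of applying Lemma~\ref{lem:cover} to $\cR(X,\emptyset)$. This piece has at most $\beta$ ports, so $\cN(X)$ has at most $\gamma$ vertices and edges. By Lemma~\ref{lem:bag} it is a summary of $X$, and it is computed in small time. Note that the bound $\gamma$ is restored at every node, so the sizes do not compound along the hierarchy.

\subsection{Maintaining the summaries}

\begin{lemma}\label{lem:maintain}
In $k^{O(1)}n^{o(1)}$ amortized time per update, one can maintain the forest, a summary of every light node, and, for every node, the list of its children that contain a terminal.
\end{lemma}
\begin{proof}
The forest and the summaries do not depend on $S$. An update of $S$ changes only the lists on one leaf-to-root path.

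Consider an edge update, and let the algorithm of Theorem~\ref{thm:grst} finish processing it. Call a node \emph{touched} if it is new, if its weight or its set of children has changed, or if it is an endpoint of the updated edge. Call a node \emph{dirty} if its subtree in the new forest contains a touched node. The amortized number of dirty nodes is $n^{o(1)}$, because the depth is at most $h$. If $X$ is not dirty, then its subtree, the weights in that subtree, and the piece $\pc X$ are all unchanged. So its summary remains valid. We process the dirty nodes bottom-up, and recompute the summary of each light one in small time. The lists are corrected in the same pass, with one insertion or deletion for each child that has moved or is dirty.

It remains to list the edges leaving a dirty light node $X$. We use syndromes for this. Identify the pairs of vertices with distinct nonzero elements of a field of characteristic $2$ and size $n^{O(1)}$. Each node stores the sums $\sum_e e^j$, for $1\le j\le2\beta$, over the edges $e$ leaving it. In characteristic $2$, the sums of a node are the sums of those of its children. So they can be corrected in small time for each child that has moved or is dirty. If at most $\beta$ edges leave $X$, they are recovered from these sums by syndrome decoding of BCH codes, in deterministic time polynomial in $\beta$ and $\log n$ (see \cite[Section~6]{DORS08}).
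\end{proof}

\section{Finding witnesses}\label{sec:witness}

\subsection{The quotient graph of a marked set}

Let $K\subseteq V$ be a set of \emph{marked} vertices. A node is marked if it contains a marked vertex. We associate a piece with every marked light node $X$.
\begin{itemize}
\item If $X$ is a leaf, its piece is $\pc X$.
\item Otherwise, let $\cY_X$ be the set of its marked light parts. Its piece is either $\cB(X,\cY_X)$ or $\cR(X,\cY_X)$. We shall say later which of the two is used.
\end{itemize}
Every vertex of a marked tree is covered by exactly one of these pieces, namely that of its lowest marked light ancestor (possibly the vertex itself). Joining the pieces along their common ports gives a graph $J$. It is a quotient of the union of those components of $G$ that contain a marked vertex. Observe that a marked vertex either forms a piece by itself, or is a heavy leaf and is mapped to a centre.

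\begin{lemma}\label{lem:transfer}
Let $U\subseteq V$ satisfy $c(U)\le k$, and let $\tau$ be given by ${\cal P}_2$. There is a vertex set $\widetilde U$ of $J$ with the following properties.
\begin{enumerate}
\item $c(\widetilde U)\le c(U)$.
\item A marked vertex lies in $U$ if and only if its image lies in $\widetilde U$.
\item If $\tau(X)=0$, then $\widetilde U$ contains at most $\beta\gamma$ vertices of the piece of $X$, and not its centre. If $\tau$ is $0$ on the whole subtree of $X$, then $\widetilde U$ contains no vertex of this piece.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the colouring of $G$ of cost $c(U)$ given by $U$. Keep it on the pieces of leaves, and replace it on every other piece as in Lemma~\ref{lem:bag}. The ports keep their colours, so we obtain a colouring of $J$ of cost at most $c(U)$. Let $\widetilde U$ be its set of vertices of colour $1$. This gives (1), and (3) follows from Lemma~\ref{lem:bag}. For (2), a marked light leaf keeps its colour. A marked heavy leaf that is a part of $X$ has colour $\tau(X)$, and so does the centre to which it is mapped.
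\end{proof}

Our first use of this construction is for a set $K$ that is given explicitly.

\begin{lemma}\label{lem:demand}
Given $K\subseteq V$, one can build a graph $J$ in time $|K|$ times a small factor, with the following property for all disjoint $A,B\subseteq K$. If $G$ has a cut of capacity at most $k$ separating $A$ from $B$, then $J$ has a cut separating their images, and every minimum such cut lifts to a minimum cut of $G$ separating $A$ from $B$.
\end{lemma}
\begin{proof}
Use reduced bags throughout. There are at most $(h+1)|K|$ marked nodes, and each is a hole of at most one node. So Lemma~\ref{lem:reduced} bounds the time. Every cut of $J$ lifts to a cut of $G$ with the same edges. Conversely, apply Lemma~\ref{lem:transfer} to a minimum cut of $G$ separating $A$ from $B$.
\end{proof}

\subsection{Searching the quotient graph of all terminals}

We now mark all the terminals. The resulting graph $J$ may be as large as $G$, so we shall only explore it locally.

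\begin{theorem}\label{thm:witness}
Let $x$ be a vertex connected to a terminal. In small time one can compute a set $Q(x)\subseteq S$ that meets every lean set $U$ with $x\in U$ and $c(U)\le k$.
\end{theorem}

The rest of this section proves Theorem~\ref{thm:witness}. Let $K=S\cup\{x\}$. Call a light non-leaf node \emph{crowded} if more than $\beta$ of its parts contain a terminal. We define $J$ using the bag for each crowded node, and the reduced bag for every other marked light non-leaf node. The \emph{sinks} of $J$ are the images of the terminals and the centres of the crowded nodes.

A node that is not crowded has at most $\beta+1$ holes. By Lemma~\ref{lem:reduced}, there is a small integer $\Delta\ge\beta\gamma$ that bounds the number of vertices and the number of edges in the piece of any such node, and of any marked light leaf. In the piece of a crowded node, every vertex other than the centre has degree at most $\gamma$. So every non-sink of $J$ has degree at most $\Delta$.

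Each marked light node $X$ has a list $Q_X$ of terminals. If $X$ is a leaf, then $Q_X=X\cap S$. Otherwise, take $\beta+1$ parts of $X$ that contain a terminal, or all such parts if there are fewer, and let $Q_X$ contain one terminal from each. Following the lists of Lemma~\ref{lem:maintain} down from $X$, we can compute $Q_X$ and decide whether $X$ is crowded in $O(\beta h)$ time. If $X$ is not crowded, this also finds its holes and tells us whether its centre is a sink.

We can now read the adjacency list of a non-sink of $J$ in small time. To cross a port, walk up the forest from its other end to the lowest marked light node $X$. If $X$ is not crowded, build its piece when it is first needed. If $X$ is crowded, access its bag implicitly, as in Section~\ref{sec:summary}. A light part is a hole exactly when it contains a terminal or $x$, and this can be tested in small time.

\paragraph{The algorithm.}
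Apply Lemma~\ref{lem:search} to $J$, starting from the image of $x$, with
\[ L=(\beta h+h+1)\,\Delta .\]
The image of $x$ is connected to a sink, as that lemma requires. Let $R$ be the resulting set. Return the union $Q(x)$ of the lists $Q_X$ over the nodes $X$ whose piece contains a vertex of $R$. All of this takes small time.

\paragraph{Correctness.}
Fix a lean set $U$ with $x\in U$ and $c(U)\le k$. Let $\tau$ and $\widetilde U$ be as in Lemma~\ref{lem:transfer}. Then $\widetilde U$ contains the image of $x$, and $c(\widetilde U)\le k$.

\begin{lemma}\label{lem:stable}
The set $\widetilde U$ is stable in $J$.
\end{lemma}
\begin{proof}
Let $W\subseteq\widetilde U$ contain no sink, and let $U'\subseteq V$ be the lift of $\widetilde U\setminus W$. Every terminal is marked and is mapped to a sink. So $U'\cap S=U\cap S$ by Lemma~\ref{lem:transfer}(2). Since $U$ is lean, we get
$c(\widetilde U\setminus W)=c(U')\ge c(U)\ge c(\widetilde U)$.
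\end{proof}

Call a node \emph{mixed} if $\tau$ is not constant on its subtree. A mixed node is a proper ancestor of one of the at most $\beta$ nodes coloured differently from their parents. So at most $\beta h$ nodes are mixed. The next lemma says that $\widetilde U$ is confined to few vertices, except in places where the lists $Q_X$ reveal a terminal of $U$.

\begin{lemma}\label{lem:confined}
Let $X$ be a marked light node whose piece meets $\widetilde U$, and suppose $Q_X\cap U=\emptyset$.
\begin{enumerate}
\item The piece of $X$ has at most $\Delta$ vertices in $\widetilde U$, and none of them is a sink.
\item $X$ is mixed or contains $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
For assertion (1), suppose first that $X$ is crowded. By Lemma~\ref{lem:deviant}, one of the $\beta+1$ parts used for $Q_X$ is not deviant. The terminal chosen from it has colour $\tau(X)$ and is not in $U$. Hence $\tau(X)=0$. By Lemma~\ref{lem:transfer}(3), $\widetilde U$ contains at most $\beta\gamma\le\Delta$ vertices of the piece and avoids its centre, which is its only sink.

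Suppose now that $X$ is not crowded. Its piece has at most $\Delta$ vertices altogether. A sink in this piece is the image of a terminal $t$, which is either $X$ itself or a heavy-leaf part of $X$. In both cases $t\in Q_X$, and so $t\notin U$. By Lemma~\ref{lem:transfer}(2), the sink is not in $\widetilde U$.

For assertion (2), suppose that $X$ is not mixed. Its piece meets $\widetilde U$, so $\tau$ is $1$ on its subtree by Lemma~\ref{lem:transfer}(3). Thus $X\subseteq U$, and therefore $Q_X=\emptyset$. So $X$ contains no terminal. Being marked, it contains $x$.
\end{proof}

Suppose now that $Q(x)\cap U=\emptyset$. Then Lemma~\ref{lem:confined} applies to every node whose piece contains a vertex of $R\cap\widetilde U$. By its second assertion, there are at most $\beta h+h+1$ such nodes. By its first assertion, $R\cap\widetilde U$ contains no sink and has at most $L$ vertices. Since $\widetilde U$ is stable, this contradicts Lemma~\ref{lem:search}. The proof of Theorem~\ref{thm:witness} is complete.

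\section{The fully dynamic algorithm}\label{sec:dynamic}

\subsection{Answering a separation query}\label{sec:query}

The following lemma does not assume that $\lambda$ is known.

\begin{lemma}\label{lem:separate}
Let $A,B\subseteq V$ be disjoint, and suppose each has a vertex connected to a terminal. There is a procedure that takes time $|A|+|B|$ times a small factor, and returns either nothing or an $S$-cut separating $A$ from $B$. If $\lambda\le k$ and some $S$-mincut separates $A$ from $B$, then it returns such an $S$-mincut.
\end{lemma}
\begin{proof}
A vertex is connected to a terminal if and only if the root of its tree contains one. So we can find vertices $a\in A$ and $b\in B$ connected to terminals. Compute $Q(a)$ and $Q(b)$ by Theorem~\ref{thm:witness}. Build the graph $J$ of Lemma~\ref{lem:demand} for $K=A\cup B\cup Q(a)\cup Q(b)$.

Consider each pair $s\in Q(a)$, $t\in Q(b)$ for which $A\cup\{s\}$ and $B\cup\{t\}$ have disjoint images in $J$. With at most $k+1$ searches for an augmenting path, find a minimum cut between these images if its capacity is at most $k$. Return the cheapest cut found, if any. The number of pairs is small, which gives the time bound. Every cut found lifts to an $S$-cut separating $A$ from $B$.

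Suppose $\lambda\le k$, and let $U$ define an $S$-mincut with $A\subseteq U$ and $B\subseteq\overline U$. Both $U$ and $\overline U$ are lean. So there are $s\in Q(a)\cap U$ and $t\in Q(b)\cap\overline U$. For this pair, the cut found has capacity at most $\lambda$ by Lemma~\ref{lem:demand}.
\end{proof}

Once $\lambda$ is known, we compare it with the capacity of the returned cut. This gives part (2) of Theorem~\ref{thm:main}. We shall also need the following consequence.

\begin{lemma}\label{lem:edge}
Suppose that $1\le j\le k$ and that $\lambda\ge j$. Given an edge $e$, one can find in small time an $S$-cut of capacity $j$ containing $e$, or determine that there is none.
\end{lemma}
\begin{proof}
Such a cut would be an $S$-mincut. If the component of $e$ has no terminal, then no $S$-mincut contains $e$, because the whole component could be moved to one side. Otherwise apply Lemma~\ref{lem:separate} to the two endpoints of $e$, and test whether it returns a cut of capacity $j$.
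\end{proof}

\subsection{Maintaining the capacity of an \texorpdfstring{$S$}{S}-mincut}

We now prove part (1) of Theorem~\ref{thm:main}. Besides the structure for $G$, we keep one for each of $k+1$ supergraphs of $G$. All of them use the threshold $k+1$ in place of $k$. (For $S=V$, graphs that are kept highly connected by adding edges are also studied in \cite{Wro26}.)

For each $j\in\{1,\dots,k+1\}$ we keep a multiset $D_j$ of \emph{dummy} edges, subject to the following invariant.
\begin{center}
Every $S$-cut of the graph $G_j=G+D_j$ has capacity at least $j$.
\end{center}
Initially $D_j$ joins one terminal to each of the others by $j$ parallel edges. Updates are handled as follows.
\begin{itemize}
\item An edge inserted into $G$ is inserted into $G_j$.
\item An edge deleted from $G$ is moved to $D_j$, so $G_j$ does not change.
\item A new terminal is joined by $j$ dummy edges to some old terminal, if there is one.
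\item The removal of a terminal needs no change of edges.
\end{itemize}
Each rule preserves the invariant. For the third rule, note that a new $S$-cut must separate the new terminal from all the old ones.

After the initialization and after every update, we \emph{clean} each $D_j$. While $D_j$ is non-empty, pick any $e\in D_j$ and apply Lemma~\ref{lem:edge} to $G_j$ and $e$. If $e$ lies in no $S$-cut of capacity $j$, delete it from $D_j$ and from $G_j$. This preserves the invariant. Otherwise, record the cut that was found and stop cleaning $D_j$.

\begin{lemma}\label{lem:clean}
After the cleaning, $D_j$ is empty if and only if $\lambda\ge j$. If $\lambda\le k$, then the cut recorded for $j=\lambda+1$ is an $S$-mincut of $G$.
\end{lemma}
\begin{proof}
If $D_j$ is empty, then $G_j=G$ and the invariant gives $\lambda\ge j$. Otherwise, the recorded $S$-cut has $j$ edges in $G_j$, of which at least one is a dummy edge. So its capacity in $G$ is at most $j-1$. Both assertions follow.
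\end{proof}

Hence we can read off $\lambda$, or the fact that $\lambda>k$, from the sets $D_j$. To report an $S$-mincut, we list the edges of the recorded cut that are not dummy edges.

It remains to bound the time. Each cleaning of $D_j$ makes at most one test that does not delete a dummy edge. The initialization creates $O(k^2n)$ dummy edges in all, and each update creates $O(k^2)$. So, apart from $O(km+k^2n)$ operations charged to the preprocessing, each update causes $O(k^2)$ tests and changes to the graphs $G_j$, in the amortized sense. Each of these costs $k^{O(1)}n^{o(1)}$ amortized time by Lemmas~\ref{lem:maintain} and~\ref{lem:edge}. This completes the proof of Theorem~\ref{thm:main}.

\begin{remark}
The threshold need not be known in advance. Suppose $|S|\ge2$ throughout, and let $\lambda^*$ be the largest value that $\lambda$ takes. Start with $k=1$, and double $k$ and rebuild whenever $\lambda>k$. Then $\lambda$ is maintained exactly over $u$ updates in total time $(m+n+u)(\lambda^*+1)^{O(1)}n^{o(1)}$.
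\end{remark}

\subsection{The dependence on the threshold}

We finally prove Theorem~\ref{thm:lower}. The OMv conjecture implies the following \cite{HKNS15}. Even after polynomial-time preprocessing of an $N\times N$ Boolean matrix $M$, the Boolean products $u^{\top}Mv$ for $N$ pairs of vectors, given one pair at a time, cannot be computed in total time $O(N^{3-\epsilon'})$ for any constant $\epsilon'>0$.

Let $N=\lfloor\sqrt k\rfloor$. Take the vertices $s,t,a_1,\dots,a_N,b_1,\dots,b_N$, padded with isolated vertices, and let $S=\{s,t\}$. For each entry $M_{ij}=1$, add a path $s,a_i,b_j,t$ made of three new edges. Let $w\le k$ be the number of these paths. A set $U$ with $s\in U$ and $t\notin U$ has capacity at least $w$. Equality holds if and only if there is no entry $M_{ij}=1$ with $a_i\notin U$ and $b_j\in U$.

Given $(u,v)$, insert an edge $(a_i,t)$ for each $u_i=1$ and an edge $(s,b_j)$ for each $v_j=1$. A cut of capacity $w$ must now also exclude all these $a_i$ and include all these $b_j$. Such a cut exists if and only if $u^{\top}Mv=0$. So the product can be read from $\lambda$, after which we delete the new edges. There are $O(N^2)$ edges and updates in all. An update time of $O(k^{1/2-\epsilon})$ would thus give total time $O(N^{3-2\epsilon})$, a contradiction.

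\section{Conclusion}

We have shown that the Steiner mincuts of an arbitrary terminal set can be maintained and queried deterministically, under all four kinds of updates, in subpolynomial time whenever their capacity is subpolynomial. In the carcass, the link between a vertex and the terminals is stored in the projection mapping. In the dynamic setting, balanced flows allow this link to be recovered on demand.

Two questions remain. The first is whether the update time can be made worst-case. Amortization enters both through the hierarchy and through the dummy edges. The second is the true dependence on $\lambda$, where there is a wide gap between Theorems~\ref{thm:main} and~\ref{thm:lower}.

\begin{thebibliography}{99}
\small
\bibitem{BP22} S.~Baswana and A.~Pandey. Sensitivity oracles for all-pairs mincuts. SODA 2022.
\bibitem{BP25} S.~Baswana and A.~Pandey. The connectivity carcass of a vertex subset in a graph: both odd and even case. SOSA 2025; arXiv:2503.06266.
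\bibitem{BKP26} K.~Bhanja, Y.~Kenneth-Mordoch, and A.~Petruschka. An optimal structure for all-pairs nearest mincuts and sensitivity oracles for edge insertions. arXiv:2609.31290, 2026.
\bibitem{BPP26} K.~Bhanja, M.~Parter, and A.~Petruschka. Beyond Gomory-Hu: all-pairs $\times$ all-pairs mincuts in $O(n)$ space. arXiv:2611.06478, 2026.
\bibitem{CDK21} P.~Chalermsook, S.~Das, Y.~Kook, B.~Laekhanukit, Y.~P.~Liu, R.~Peng, M.~Sellke, and D.~Vaz. Vertex sparsification for edge connectivity. SODA 2021.
\bibitem{CGGRT26} A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj, and T.~Thierauf. Bipartite matching is in NC. Preprint, 2026.
\bibitem{DKL76} E.~A.~Dinitz, A.~V.~Karzanov, and M.~V.~Lomonosov. On the structure of a family of minimum weighted cuts in a graph. In \emph{Studies in Discrete Optimization}, Nauka, 1976.
\bibitem{DV94} Y.~Dinitz and A.~Vainshtein. The connectivity carcass of a vertex subset in a graph and its incremental maintenance. STOC 1994.
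\bibitem{DV95} Y.~Dinitz and A.~Vainshtein. Locally orientable graphs, cell structures, and a new algorithm for the incremental maintenance of connectivity carcasses. SODA 1995.
\bibitem{DV00} Y.~Dinitz and A.~Vainshtein. The general structure of edge-connectivity of a vertex subset in a graph and its incremental maintenance. Odd case. \emph{SIAM J. Comput.} 30(3), 2000.
\bibitem{DORS08} Y.~Dodis, R.~Ostrovsky, L.~Reyzin, and A.~Smith. Fuzzy extractors: how to generate strong keys from biometrics and other noisy data. \emph{SIAM J. Comput.} 38(1), 2008.
\bibitem{EHL26} A.~El-Hayek, M.~Henzinger, and J.~Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. SODA 2026.
\bibitem{GT88} A.~V.~Goldberg and R.~E.~Tarjan. A new approach to the maximum-flow problem. \emph{J. ACM} 35(4), 1988.
\bibitem{GRST21} G.~Goranci, H.~R\"acke, T.~Saranurak, and Z.~Tan. The expander hierarchy and its applications to dynamic graph algorithms. SODA 2021; arXiv:2005.02369.
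\bibitem{HHS24} Z.~He, S.-E.~Huang, and T.~Saranurak. Cactus representations in polylogarithmic max-flow via maximal isolating mincuts. SODA 2024.
\bibitem{HKNS15} M.~Henzinger, S.~Krinninger, D.~Nanongkai, and T.~Saranurak. Unifying and strengthening hardness for dynamic problems via the online matrix-vector multiplication conjecture. STOC 2015.
\bibitem{HRW20} M.~Henzinger, S.~Rao, and D.~Wang. Local flow partitioning for faster edge connectivity. \emph{SIAM J. Comput.} 49(1), 2020.
\bibitem{JS21} W.~Jin and X.~Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. FOCS 2021.
\bibitem{JST24} W.~Jin, X.~Sun, and M.~Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024.
\bibitem{KT11} K.~Kawarabayashi and M.~Thorup. The minimum $k$-way cut of bounded size is fixed-parameter tractable. FOCS 2011.
\bibitem{KK26} Y.~Kenneth-Mordoch and R.~Krauthgamer. Fully dynamic edge connectivity in $\tilde O(n^{12/13})$ time. arXiv:2607.10689, 2026.
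\bibitem{KoK26} T.~Koana and S.~Kumabe. A deterministic polynomial kernel for odd cycle transversal. arXiv:2609.29141, 2026.
\bibitem{KS26} S.~Kopparty and S.~Saraf. On the CGGRT criterion for detecting bipartite perfect matchings in NC. arXiv:2607.15554, 2026.
\bibitem{KW20} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: new tools for kernelization. \emph{J. ACM} 67(3), 2020.
\bibitem{Liu21} Y.~P.~Liu. Vertex sparsification for edge connectivity in polynomial time. arXiv:2011.15101, 2020.
\bibitem{Meg74} N.~Megiddo. Optimal flows in networks with multiple sources and sinks. \emph{Math. Programming} 7, 1974.
\bibitem{MPY26} S.~Meierhans, M.~Probst Gutenberg, and Y.-C.~Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. arXiv:2610.00491, 2026.
\bibitem{PQ80} J.-C.~Picard and M.~Queyranne. On the structure of all minimum cuts in a network and applications. \emph{Math. Programming Study} 13, 1980.
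\bibitem{SW19} T.~Saranurak and D.~Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
\bibitem{Tho07} M.~Thorup. Fully-dynamic min-cut. \emph{Combinatorica} 27(1), 2007.
\bibitem{Wro26} B.~Wrobel. Dynamic framework for edge-connectivity maintenance of simple graphs. arXiv:2601.20137, 2026.
\end{thebibliography}

\appendix
\section{Deterministic cut covering}\label{app:cover}

We prove Lemma~\ref{lem:cover} to keep the article self-contained, and claim no novelty for it. The tensor argument is that of Kratsch and Wahlstr\"om \cite{KW20}. Replacing their random vectors by subspaces of approximately the right dimension is the approach of Koana and Kumabe \cite{KoK26}. The Wronskian argument follows the ideas in \cite{CGGRT26,KS26}.

A piece with no ports can be merged into one vertex. So consider a piece with $p\ge1$ ports, and in this appendix let $V$ be its vertex set. For $X\subseteq V$, let $r(X)$ be the largest number of edge-disjoint paths that begin with a port and end in $X$. By Menger's theorem,
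\[ r(X)=\min\{g(U):U\subseteq\overline X\},\qquad\text{where } g(U)=c(U)+p(\overline U). \]
By \eqref{eq:remove}, a set $U$ is tight exactly when $g(U')>g(U)$ for all $U'\subsetneq U$. Hence
\begin{equation}\label{eq:rank}
r(\overline U\cup\{u\})\ge r(\overline U)+1\qquad\text{for every tight set $U$ and every $u\in U$.}
\end{equation}

\subsection{Representing the function \texorpdfstring{$r$}{r} by subspaces}

\begin{lemma}\label{lem:represent}
In deterministic polynomial time one can compute an integer $D\ge1$ and subspaces $Y_v$, $v\in V$, of a rational vector space such that, for every $X\subseteq V$, the sum $Y_X=\sum_{v\in X}Y_v$ satisfies
\[ D\,r(X)\le\dim Y_X\le D\,r(X)+D/2 .\]
\end{lemma}
\begin{proof}
Replace each inner edge by two opposite \emph{inner arcs}, and each port by an arc into its end. Let $M$ be the number of arcs, and put $\eta=2M^3$ and $D=2M\eta$. Give each arc $j$ two integers $a_j,b_j\in\{1,\dots,2M\}$, all distinct. We work with rational functions in a variable $z$. Let $B_j$ be the span of $(z-a_j)^{-1},\dots,(z-a_j)^{-D}$. For an inner arc $i$, let $\Gamma_i$ consist of $i$ and all arcs into the tail of $i$, and let
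\[ E_i=\left\{\frac{\varphi(z)\,(z-b_i)^{D(|\Gamma_i|-1)}}{\prod_{j\in\Gamma_i}(z-a_j)^{D}}\ :\ \varphi\in\mathbb Q[z],\ \deg\varphi<D-\eta\right\}. \]
The space $E_i$ has dimension $D-\eta$. By partial fractions, it lies in $\bigoplus_{j\in\Gamma_i}B_j$.

\smallskip\noindent
\emph{Claim.} Let $I$ be a set of arcs such that the sets $\Gamma_i\setminus I$, over all inner arcs $i$, have distinct representatives. Then the spaces $E_i$, together with the spaces $B_j$ for $j\in I$, are linearly independent.

\smallskip
Suppose not. Then there are $t\ge2$ nonzero functions $f_1,\dots,f_t$, from different spaces, that sum to zero and of which any $t-1$ are linearly independent. Let $\Gamma^\ell$ be $\Gamma_i$ if $f_\ell\in E_i$, and $\{j\}$ if $f_\ell\in B_j$. Let $\Gamma$ be the union of these sets. They have distinct representatives, so $t\le|\Gamma|\le M$.

The Wronskian $\omega$ of any $t-1$ of the functions is nonzero. Up to sign, it does not depend on which function is left out. Its only poles are at the points $a_j$ with $j\in\Gamma$. Suppose $j$ lies in $d_j$ of the sets $\Gamma^\ell$. Leaving out a function whose set contains $j$ shows that the order of $\omega$ at $a_j$ is at least $-D(d_j-1)-t^2$. If $f_\ell\in E_i$, then keeping $f_\ell$ shows that the order of $\omega$ at $b_i$ is at least $D(|\Gamma^\ell|-1)-t$. The degree of a nonzero rational function is the sum of its orders at all complex points. Since $\sum_jd_j=\sum_\ell|\Gamma^\ell|$, we obtain
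\[ \deg\omega\ \ge\ D(|\Gamma|-t)-Mt^2-t^2\ \ge\ -\eta. \]
On the other hand, every $f_\ell$ has negative degree. The spaces $B_j$ are independent, so some $f_\ell$ lies in a space $E_i$, and its degree is less than $-\eta$. Differentiation does not raise the degree. So keeping this function shows that $\deg\omega<-\eta$. This contradiction proves the claim.

\smallskip
Let $Y=\bigl(\bigoplus_jB_j\bigr)\big/\sum_iE_i$. Let $Y_v$ be the image in $Y$ of the sum of the spaces $B_j$ over the arcs $j$ into $v$. All dimensions and bit lengths are polynomial, so these spaces can be computed by Gaussian elimination.

For the lower bound, take $r(X)$ edge-disjoint paths from the ports to $X$, and let $I$ be the set of their last arcs. Represent each inner arc on a path by the arc preceding it, and every other inner arc by itself. These representatives are distinct and avoid $I$. By the claim, $\bigoplus_{j\in I}B_j$ maps injectively into $Y_X$.

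For the upper bound, choose $U\subseteq\overline X$ with $g(U)=r(X)$. Let $w$ be the number of inner arcs with both ends in $\overline U$. Exactly $g(U)+w$ arcs have their head in $\overline U$. The sum of their spaces $B_j$ contains the spaces $E_i$ of those $w$ arcs. These spaces are independent by the claim with $I=\emptyset$. Hence
\[ \dim Y_X\le\dim Y_{\overline U}\le D\bigl(g(U)+w\bigr)-(D-\eta)w\le D\,r(X)+D/2. \qedhere\]
\end{proof}

We have $Y=Y_V$ and $r(V)=p$, so $\dim Y\le2Dp$. Moreover, let $U$ be tight and $u\in U$. By \eqref{eq:rank} and Lemma~\ref{lem:represent}, the image of $Y_u$ in $Y/Y_{\overline U}$ has dimension at least $D/2$.

\subsection{Finding an edge to contract}

For a colouring $\alpha$ of the ports, $\cost_\alpha$ is submodular. So it has a least minimizer $U_\alpha$, which is tight by Lemma~\ref{lem:tight}. Let $\bar\alpha$ be the opposite colouring. The complement of $U_{\bar\alpha}$ is the largest minimizer of $\cost_\alpha$. Call an inner arc \emph{$\alpha$-essential} if it goes from $U_\alpha$ to $U_{\bar\alpha}$. The number of such arcs is at most $c(U_\alpha)\le\cost_\alpha(\emptyset)\le p$.

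We select arcs in $p$ rounds. Each round starts with the zero subspace $\Omega$ of $Y\otimes Y$, and goes through the inner arcs not yet selected. If adding $Y_u\otimes Y_v$ to $\Omega$ raises its dimension by at least $D^2/4$, we add it and select the arc $(u,v)$. Since $\dim(Y\otimes Y)\le4D^2p^2$, at most $16p^3$ arcs are selected in all.

\begin{lemma}\label{lem:select}
For every $\alpha$, every $\alpha$-essential arc is selected.
\end{lemma}
\begin{proof}
Let $\pi$ be the natural map from $Y\otimes Y$ to $\bigl(Y/Y_{\overline{U_\alpha}}\bigr)\otimes\bigl(Y/Y_{\overline{U_{\bar\alpha}}}\bigr)$. If $(u,v)$ is not $\alpha$-essential, then $\pi$ vanishes on $Y_u\otimes Y_v$. If it is, then the image of $Y_u\otimes Y_v$ has dimension at least $D^2/4$.

Consider a round that begins with some $\alpha$-essential arc unselected. Until it selects an $\alpha$-essential arc, $\Omega$ stays in the kernel of $\pi$. So it selects the first unselected $\alpha$-essential arc that it meets. As there are at most $p$ such arcs, all of them are selected within $p$ rounds.
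\end{proof}

Suppose the piece has more than $16p^3$ inner edges. Then for some inner edge $(u,v)$, neither of its two arcs is selected. Fix any $\alpha$. If both the least and the largest minimizer of $\cost_\alpha$ separated $u$ from $v$, then one of these two arcs would be $\alpha$-essential, contradicting Lemma~\ref{lem:select}. So some minimizer keeps $u$ and $v$ together. Merging $u$ and $v$ therefore preserves the minimum of $\cost_\alpha$ for every $\alpha$.

We merge them and repeat the whole procedure until at most $16p^3$ inner edges remain. Finally we merge all vertices of degree $0$ into one. The result has at most $16p^3+p$ edges and at most $32p^3+p+1$ vertices, and every colouring of the original piece is matched in it. This proves Lemma~\ref{lem:cover}.

\end{document}
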